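\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\makeop}{\mathtt{make\_string}}
\newcommand{\concop}{\mathtt{concat}}
\newcommand{\splitop}{\mathtt{split}}
\newcommand{\compop}{\mathtt{compare}}
\newcommand{\lcpop}{\mathtt{LCP}}
\newcommand{\coll}{\mathcal{W}}
\newcommand{\parse}{\textsc{Parse}}
\newcommand{\name}{\mathit{name}}
\newcommand{\cost}{\mathit{cost}}
\newcommand{\eps}{\varepsilon}
\newcommand{\at}[1]{\langle #1\rangle}

\title{Optimal Dynamic Strings without Randomization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a collection of strings that grows by adding letters and by concatenating or splitting its members. A query asks for the lexicographic order of two members or for the length of their longest common prefix. Gawrychowski, Karczmarz, Kociumaka, Łącki, and Sankowski gave a randomized structure with constant-time queries and with updates in $O(\log n)$ time with high probability, where $n$ is the total length of the strings. They also proved a matching lower bound. The known deterministic structures are slower for two separate reasons: symmetry breaking costs a factor of $\log^* n$, and replacing hash tables costs a factor of at least $\log\log n$.

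We remove both factors. Our structure is deterministic, performs updates in $O(\log n)$ worst-case time, answers queries in $O(1)$ worst-case time, and uses $O(\log n)$ words of space per update. This settles the deterministic complexity of the problem.
\end{abstract}

\section{Introduction}

Consider a program that treats strings as values: it glues them together, cuts them apart, keeps the old versions, and uses the results as keys of a search tree. The strings may soon become exponentially long, so they have to be stored implicitly. Comparisons should nevertheless be fast, even between strings assembled in unrelated ways. This is the \emph{dynamic strings} problem. We maintain a collection $\coll$ under the following operations, none of which destroys its arguments:
\begin{itemize}
\item $\makeop(a)$ adds the string consisting of the letter $a$;
\item $\concop(w,z)$ adds $wz$, and $\splitop(w,k)$ adds $w[..k]$ and $w[k+1..]$;
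\item $\compop(w,z)$ tells whether $w<z$, $w=z$, or $w>z$;
\item $\lcpop(w,z)$ returns the length of the longest common prefix of $w$ and $z$.
\end{itemize}
Strings are passed by handles, and $n$ denotes their total length after the current operation.

Gawrychowski et al.~\cite{GKKLS} determined the randomized complexity of this problem. Their structure relies on randomness both to parse the strings and to store the resulting grammar. We show that neither use is necessary.

\subsection{Our Results}

\paragraph{Deterministic Dynamic Strings}
After the work of Sundar and Tarjan~\cite{ST}, the first polylogarithmic bounds for equality testing were obtained by Mehlhorn et al.~\cite{MSU}. Alstrup et al.~\cite{ABR} reduced an update to $O(\log n\log^* n)$ operations on a hash table. Gawrychowski et al.~\cite{GKKLS} achieved $O(\log n)$ time per update with high probability, and $O(1)$ time for $\compop$ and $\lcpop$. They also showed that, with words of $\Theta(\log n)$ bits, updates or equality queries need $\Omega(\log n)$ amortized time~\cite[Theorem 7.1]{GKKLS}. A simpler solution, which is Monte Carlo and has slower queries, is due to Lipták et al.~\cite{LMN}.

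The fastest published deterministic structure we know of is that of Kempa and Kociumaka~\cite[Section 8]{KK}. It spends $\log n\,(\log\log n)^{2-o(1)}$ time on an update or an $\lcpop$ query, with most of the overhead caused by deterministic dictionaries. Very recently, Hu et al.~\cite{HKKL} gave a dictionary with operations in $(\log\log n)^{1+o(1)}$ time, which reduces this overhead. They also proved that deterministic linear-space dictionaries need $\Omega(\log\log n)$ time per operation. Hence substituting a better dictionary cannot give logarithmic updates, and even a free dictionary would leave the factor $\log^* n$.

We obtain $O(\log n)$ time for updates and $O(1)$ time for both queries, deterministically and in the worst case (Theorem~\ref{thm:main}). By the lower bound above, this is optimal. The structure does not need to know $n$ in advance, and it accesses letters only by comparisons. Being deterministic, it keeps its guarantees against an adversary who sees its memory.

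\paragraph{Straight-line Grammars}
A rule $X\to YZ$ is a single $\concop$. Thus a straight-line grammar can be read online in $O(\log n)$ deterministic time per rule, with constant-time comparisons between the non-terminals read so far. The deterministic equality test of Jeż~\cite{Jez} has the same cost per rule, but needs the whole grammar in advance.

\paragraph{Long Explicit Strings}
As in~\cite{MSU}, our $\makeop$ takes one letter. The structure of~\cite{GKKLS} also accepts an explicit string $w$, in $O(\log n+|w|)$ time with high probability. We do not match this bound. For integer letters we get $O(\log n+|w|(\log\log n)^2/\log\log\log n)$ time (Theorem~\ref{thm:long}), and we leave open whether a deterministic structure can avoid the extra factor.

\subsection{Related Techniques}

Like~\cite{MSU,ABR,KK}, we parse strings by alternating run-length encoding with the deterministic coin tossing of Cole and Vishkin~\cite{CV}. Our phrases overlap in their delimiters, as in the prefix-free parsing of Boucher et al.~\cite{PFP}. The idea that a chain of dependent lookups is cheaper than as many independent ones appears, with amortized bounds, in the cascades of \textsc{cons} operations of Sundar and Tarjan~\cite{ST}. Dictionaries graded by popularity are also used in~\cite{HKKL}, and our tokens move as in a rotor-router walk. We get worst-case bounds from the scheduling game of~\cite{DS,LO}. From~\cite{GKKLS} we take the use of bit masks with level ancestors, the level-by-level search for the longest common prefix, and the trie that answers the queries.

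\subsection{Organization of the Paper}

Section~\ref{sec:prelim} lists the known tools. Section~\ref{sec:overview} defines the parse and describes how an update changes it. Section~\ref{sec:hered} proves the counting lemma on which the analysis rests. Sections~\ref{sec:nav} and~\ref{sec:adding} implement updates and equality tests. Section~\ref{sec:order} adds $\compop$ and $\lcpop$, and Section~\ref{sec:long} deals with long explicit strings.

\section{Preliminaries}\label{sec:prelim}

Strings are indexed from $1$, and $\eps$ is the empty string. We work on the word RAM with multiplication and word size $B\ge\log n$, and we freely enlarge $B$ by a constant factor. In asymptotic bounds, $n$ is at least a large constant. All bounds, including those of the following tools, are deterministic and worst-case.

\begin{lemma}[\cite{PT}]\label{lem:dict}
A dictionary with $d$ keys of $O(1)$ words can be kept in linear space, with insertions, lookups, and predecessor queries in $O(1+\log_B d)$ time.
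\end{lemma}

In particular, $O(\log\log n)$ operations on dictionaries of size $n^{O(1)}$ take $O(\log n)$ time in total.

\begin{lemma}[globally biased trees~\cite{BST}]\label{lem:biased}
A sequence of $k$ items with positive weights $\omega_1,\dots,\omega_k$ of total $W$ can be stored in the leaves of a tree whose inner nodes have two or three children, so that:
\begin{enumerate}[(a)]
\item item $j$ has depth $O(1+\log(W/\omega_j))$, and the same bound holds for the time of splitting the sequence into item $j$ and the parts on its two sides;
\item two sequences of combined weight $W$ can be joined in $O(1+\log(W/(\omega^-+\omega^+)))$ time, where $\omega^-$ and $\omega^+$ are the weights of the items that become adjacent.
\end{enumerate}
\end{lemma}

These operations descend from the given roots and spend constant time per visited node. Hence they also run in $O(k)$ time, and copying the visited nodes leaves their arguments intact. Each node may carry $O(1)$ words computable from those of its children.

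\begin{lemma}[\cite{DS}]\label{lem:game}
Consider at most $k$ counters, initially zero. Suppose that we alternately increase them by at most $a$ in total and reset a largest one to zero. Then all counters are $O(a(1+\log k))$ at all times.
\end{lemma}

\begin{lemma}[\cite{AT}]\label{lem:seq}
In a set of $k$ sequences of machine words, one can insert a sequence of length $\ell$, or find its lexicographic neighbors, in $O(\ell+\log k)$ time.
\end{lemma}

\begin{lemma}[{\cite[Section 8.7]{GKKLS}, using~\cite{CH,DS}}]\label{lem:trie}
A compacted trie with $k$ leaves can be maintained so that finding a child by its first letter, subdividing an edge, and adding a leaf take $O(\log k)$ time, while the lowest common ancestor and the order of two leaves are found in $O(1)$ time.
\end{lemma}

We also use order-maintenance lists~\cite{DS}, which insert an element next to a given one, and compare two elements, in $O(1)$ time.

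\section{Overview of Our Result}\label{sec:overview}

\subsection{Representing a String}\label{sec:parse}

The \emph{symbols} of level $0$ are the letters and two sentinels $\#$ and $\$$. Every symbol is either \emph{marked} or unmarked. A symbol of level $i+1$, also called a \emph{phrase}, is a string of at least two level-$i$ symbols in which exactly the first and the last position hold marked symbols. For a string $x$ of level-$i$ symbols, $\parse(x)$ lists the fragments between consecutive marked positions of $x$, with both ends included. Neighboring phrases therefore share one position. For a string $w$ of letters we put
\[ w_0=\#w\$, \qquad w_{i+1}=\parse(w_i)\quad\text{as long as } |w_i|>1 .\]
For convenience, $\coll$ contains $\eps$ from the start. We store one record for every symbol occurring in some $w_i$ with $w\in\coll$. Records get consecutive integer \emph{identifiers} when they are created.

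A symbol is \emph{outer} if its expansion to level $0$ contains a sentinel. Outer symbols are marked. By induction, only the first symbol of $w_i$ involves $\#$ and only the last one involves $\$$. A level-$i$ symbol that is not outer is marked according to $i\bmod 7$.
\begin{itemize}
\item If $i\not\equiv1,6$, the symbol is marked. The phrases of the next level are then pairs.
\item If $i\equiv1$, the symbol is a pair $(ab)$, and it is marked when $a\ne b$.
\item If $i\equiv6$, the symbol spans five consecutive symbols of level $i-4$. For integers $a\neq b$, let $\varphi(a,b)=2j+a_j$, where $j$ is the lowest position at which their bits differ and $a_j$ is that bit of $a$. \emph{Reducing} a sequence means applying $\varphi$ to all adjacent pairs. We reduce the five identifiers twice, and mark the symbol when the second of the three resulting numbers is smaller than the other two.
\end{itemize}
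The mark of a symbol depends only on the symbol and never changes.

\begin{lemma}\label{lem:parse}
Let $w\in\coll$, and let $N$ bound the identifiers.
\begin{enumerate}[(a)]
\item If $7\nmid i$, each phrase of $w_i$ is a pair or has the form $(ab)(bb)^k(bc)$ with $a\ne b\ne c$.
\item If $i\equiv6$, no two adjacent non-outer symbols of $w_i$ are both marked, and each phrase of $w_{i+1}$ has length $O(\log\log N)$.
\item There are $O(\log(|w|+2))$ levels, of total length $O(|w|+1)$. The last level is a single symbol, the \emph{root} of $w$, which determines $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i\equiv1$, consecutive symbols of $w_i$ are overlapping pairs, and exactly those with different halves are marked. This is true for the outer symbols too, and (a) follows. Two adjacent phrases of $w_{i+1}$ begin with $(ab)$ and $(bc)$, where $a\ne b$, so they are distinct.

If $a\neq b\neq c$, then $\varphi(a,b)\ne\varphi(b,c)$, since equality would give $a_j=b_j$ at a position where $a$ and $b$ differ. So reducing the identifiers of $w_{i+1}$ twice gives a sequence of numbers of magnitude $O(\log\log N)$ in which neighbors differ. The non-outer marks four levels higher correspond to its local minima. These are never adjacent. A stretch without them first increases and then decreases, so its length is $O(\log\log N)$. This proves (b).

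Finally, $1\le |w_{i+1}|\le|w_i|-1$ always holds, and (b) gives $|w_{i+1}|\le\lceil|w_i|/2\rceil$ for $i\equiv6$. Gluing the phrases of $w_{i+1}$ restores $w_i$.
\end{proof}

We call the phrases in (a) \emph{simple}, and all other phrases \emph{blocks}. By (c) there are $O(n)$ stored symbols, so blocks have length at most $K=O(\log\log n)$. We may assume $3\le K\le B$.

\subsection{Parse Trees}

The nodes of the \emph{parse tree} of $w$ are the positions of the strings $w_i$. The children of a position of $w_{i+1}$ are the positions of $w_i$ that it covers, where a position covered by two phrases is assigned to the left one. In the \emph{mirror} parse tree it is assigned to the right one. In both trees, the number of leaves below a node depends only on its symbol. We call these two numbers the \emph{widths} of the symbol.

The \emph{weight} $\omega$ is $1$ at level $0$, and $\omega(Q)=\sum_j\omega(Q[j])$ for a phrase $Q$. Each position is covered by at most two phrases, so the total weight of $w_i$ is at most $2^i(|w|+2)=n^{O(1)}$.

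\subsection{Updating the Collection}\label{sec:splice}

Every update consists of one or two \emph{splices}. A splice is given strings $\alpha,\beta\in\coll$, a non-empty proper prefix $x_0$ of $\alpha_0$, a non-empty proper suffix $y_0$ of $\beta_0$, and a string $M_0$ of at most one letter. It adds the string $\gamma$ with $\gamma_0=x_0M_0y_0$.

Let $x_{i+1}=\parse(x_i)$ and $y_{i+1}=\parse(y_i)$. Let $u_i$ be the suffix of $x_i$ that starts at its last marked position, and let $v_i$ be the prefix of $y_i$ that ends at its first marked position. A non-empty $x_i$ begins with an outer symbol, so $u_i$ is well defined, and likewise $v_i$. If $x_i$ or $y_i$ is empty, then so is $u_i$ or $v_i$.

\begin{lemma}\label{lem:splice}
On every level, $\gamma_i=x_iM_iy_i$, where $M_{i+1}=\parse(u_iM_iv_i)$. If $|\gamma_i|>1$, then $M_{i+1}$ is non-empty and its phrases cover $u_iM_iv_i$. Moreover, $|M_i|\le c:=18$.
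\end{lemma}
\begin{proof}
The phrases of $x_iM_iy_i$ that lie neither within $x_i$ nor within $y_i$ are those of $u_iM_iv_i$. If $x_i$ is empty, the first symbol of $\gamma_i$ belongs to $M_i$, because no symbol of $y_i$ involves $\#$. The same holds on the right. Thus, if $|\gamma_i|>1$, the string $u_iM_iv_i$ begins and ends at two different marked positions.

The length $|M_{i+1}|$ is at most one plus the number of marked positions of $M_i$. For $i\equiv6$ this number is at most $|M_i|/2+2$, by Lemma~\ref{lem:parse}(b). So $|M_{7j}|\le12$ implies that the next six lengths are at most $18$ and that $|M_{7j+7}|\le12$.
\end{proof}

We refer to the positions of $M_i$, together with their symbols, as \emph{entries}. An entry of $M_{i+1}$ has the form $Q=umv$, where $u\in\{\eps,u_i\}$, $v\in\{\eps,v_i\}$, and the \emph{middle} $m$ is a fragment of $M_i$. The middle is non-empty for $i\ge1$. Only the first entry can have $u\neq\eps$, and only the last one can have $v\ne\eps$.

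A symbol is \emph{old} if it was stored before the current splice, and \emph{new} otherwise. The symbols of $u_i$ and $v_i$ are old, and a phrase containing a new symbol is new.

\begin{definition}
A phrase created for an entry $umv$ is \emph{easy} if $m$ contains a new symbol, the first symbol of $m$ is new in case $u\ne\eps$, and the last symbol of $m$ is new in case $v\neq\eps$. Every other stored phrase is \emph{hard}. This status is fixed when the phrase is created.
\end{definition}

\subsection{Comparison to Previous Approaches}

Earlier deterministic structures apply $\varphi$ about $\log^*n$ times. Their blocks have constant length, but about $\log^*n$ of them change on each level. We apply $\varphi$ twice, so only $O(1)$ phrases change per level. The price is that blocks are too long to be read, and we must still decide whether each of them is already stored.

We solve this by treating the two kinds of phrases differently. An easy phrase need not be entered in any dictionary, because it can be found from its youngest symbol. A splice turns out to create only $O(1)$ hard phrases \emph{on all levels together}. We can therefore afford to register a hard phrase under every factorization in which it may be requested later.

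\section{Hereditary Properties}\label{sec:hered}

Fix a splice. A coloring of the symbols with black and white is \emph{hereditary} if every phrase containing a black symbol is black.

\begin{lemma}\label{lem:count}
For a hereditary coloring, the following objects number at most $2c$ in total, over all $i\ge1$ with $|\gamma_i|>1$:
\begin{enumerate}[(a)]
\item black entries of $M_{i+1}$ whose middle is entirely white;
\item white unmarked entries of $M_i$, provided that $M_i$ has a black entry.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a_i$ and $b_i$ count the two kinds of objects, and let $\nu_i$ count the white entries of $M_i$. Let $h\geq1$ be the least index such that $M_h$ has a black entry; without such an index there is nothing to count. The indices $i<h$ contribute only entries of $M_h$, so at most $c$ objects.

For $i\ge h$, heredity and Lemma~\ref{lem:splice} give a black entry in $M_i$. Fix one. An entry of $M_{i+1}$ with a white middle lies wholly to its left or wholly to its right. Map such an entry to its last position in the first case, and to its first position in the second. This is an injection into the white marked entries of $M_i$. Its domain consists of the white entries of $M_{i+1}$ and the objects of kind (a). Hence $\nu_{i+1}+a_i\le\nu_i-b_i$, and so $\sum_{i\ge h}(a_i+b_i)\le\nu_h\le c$.
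\end{proof}

\begin{corollary}\label{cor:hard}
A splice creates $O(1)$ hard phrases.
\end{corollary}
\begin{proof}
Color the new symbols black. Apart from the at most two entries of $M_1$, a hard phrase without a new symbol is an object of kind (a). Suppose that a hard phrase $umv$ does contain a new symbol. Up to symmetry, $u\ne\eps$ and the first entry of $M_i$ is old. This entry is an inner position of the phrase, since a new symbol comes after it. It is therefore unmarked, and is an object of kind (b).
\end{proof}

\begin{corollary}\label{cor:pot}
Let $F$ map the symbols stored after the splice to $R$ consecutive integers, with $F(Q)\le F(s)$ whenever $s$ occurs in $Q$. Then
\[\sum_{i\ge1}\ \sum_{\text{entries } Q=umv\text{ of }M_{i+1}}\Bigl(\min_{s\text{ in }m}F(s)-F(Q)\Bigr)\le 2cR .\]
\end{corollary}
\begin{proof}
For each of the $R$ integers $\theta$, color black the symbols with $F\le\theta$. The term of $Q$ is the number of these colorings in which $Q$ is an object of kind (a).
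\end{proof}

\section{Navigating through the Phrases}\label{sec:nav}

\subsection{Access}

The record of a symbol holds its level, mark, weight, widths, and the sentinels it involves. A simple phrase is stored as at most three runs. A block is stored in a tree of Lemma~\ref{lem:biased}, with weights $\omega$. A node of this tree keeps the number of its leaves, the sums of their weights and widths, their largest identifier, and the first and last $2c$ of them.

\begin{lemma}\label{lem:access}
Let a position $j$ of a stored phrase $Q$ be given by its index or by the offset of a leaf below it. If $Q$ is a block, $j$ may also be given as the first position failing a monotone constant-time test. In $O(1+\log(\omega(Q)/\omega(Q[j])))$ time we can find $j$, read up to $c$ symbols starting there, and obtain $Q[..j-1]$ and $Q[j+1..]$. Doing this along any downward path of symbols takes $O(\log n)$ time.
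\end{lemma}
\begin{proof}
Simple phrases need only arithmetic. In a block we descend to leaf $j$ and split there. The following symbols are read from the right siblings of the nodes on the way. Along a downward path the logarithms telescope, and weights are $n^{O(1)}$.
\end{proof}

\subsection{Names of Prefixes}

We give every proper prefix $u$ of a stored phrase $Q$ a \emph{name} of $O(1)$ words. The empty prefix has a special name. If $Q$ is simple, $\name(u)$ is $(u[1],|u|)$, which determines $u$ by Lemma~\ref{lem:parse}(a). If $Q$ is a block and $|u|\le2c$, the name is $u$ itself. Otherwise it consists of $|u|$ and the oldest block beginning with $u$. Names never change, and two prefixes on the same level are equal exactly when their names are. Suffixes are named symmetrically.

For a symbol $s$, let $E(s)$ list the easy phrases of the next level created by the same splice as $s$. It has at most $c$ elements, and we store one such list per splice and level.

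\begin{lemma}\label{lem:names}
Given $Q$ and $j<|Q|$, the name of $Q[..j]$ can be found in $O(1)$ time. Maintaining this costs $O(1)$ time for a new easy phrase and $O(\log n)$ time for a new hard phrase.
\end{lemma}
\begin{proof}
Only blocks and $j>2c$ need attention. Let $d(Q)$ be the larger of $2c$ and the length of the longest prefix that $Q$ shares with an older block. If $d(Q)>2c$, the \emph{parent} of $Q$ is the oldest block beginning with that prefix. The parent has a smaller value of $d$, and the block we seek is the nearest ancestor $Q'$ of $Q$, possibly $Q$ itself, with $d(Q')<j$. We store at $Q$ a bit mask of the values of $d$ on its ancestors. It has $O(\log B)$ bits, so standard word operations count the values that are at least $j$ in constant time. One level-ancestor query then gives $Q'$. Such queries, and insertions of leaves, take $O(1)$ time~\cite{AH}. It remains to compute $d(Q)$ and the parent.

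Let $Q=umv$ be an easy entry of $M_{i+1}$. We claim that $d(Q)=\max(2c,|u|)$, so that the parent can be read from $\name(u)$. The string $u$ is a prefix of an old phrase. Suppose that another block begins with a prefix $\pi$ of $Q$ longer than $\max(2c,|u|)$. As $Q$ is easy, $\pi$ contains a new symbol, so the other block is also an entry of $M_{i+1}$. Both blocks are longer than $2c$, so they are the first entry $u_im'$ and the last entry $m''v_i$, and $|u_i|>c$. But then the first $c$ symbols of $\pi$ come from $u_i$ and the others come from $v_i$. All of them are old, a contradiction.

Hard blocks are inserted into an uncompacted trie whose edges are kept in a dictionary. Let $Q$ be a new hard block, let $\pi$ be its longest prefix shared with an older block, and suppose that $|\pi|>2c$. Let $Q'$ be the oldest block beginning with $\pi$, so that $d(Q')<|\pi|$. If $Q'$ is hard, walking down the trie finds a block beginning with $\pi$. If $Q'$ is easy, the formula for $d(Q')$ shows that $\pi$ contains a symbol $s$ that was new when $Q'$ was created. Hence $Q'\in E(s)$. We compare $Q$ directly with the block found in the trie and with the lists $E(s)$ of all its symbols. This yields $\pi$ and its name using $O(K|Q|)$ time and $O(|Q|)$ dictionary operations.
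\end{proof}

\section{Adding New Strings to the Collection}\label{sec:adding}

A splice starts by descending in the parse tree of $\alpha$ to leaf $|x_0|+1$. On level $i$ this path visits position $|x_i|+1$, and $u_i$ is the part of the parent phrase that precedes it. By Lemmas~\ref{lem:access} and~\ref{lem:names}, we get all $u_i$ and their names in $O(\log n)$ time. The mirror tree of $\beta$ gives all $v_i$. The letter in $M_0$, if any, is looked up in a balanced search tree.

We then compute $M_1,M_2,\dots$, one entry at a time. A simple entry is assembled in constant time. For a block $Q=umv$, we build a tree for $m$ in constant time and join it with $u$ and $v$. This takes $O(\cost(Q))$ time, where
\[\cost(Q)=1+[u\ne\eps]\log\frac{\omega(Q)}{\omega(m[1])}+[v\ne\eps]\log\frac{\omega(Q)}{\omega(m[|m|])}\]
and the brackets are indicators. For simple entries we put $\cost(Q)=1$. The first entry of $M_{i+1}$ contains the first entry of $M_i$, and the same holds for the last entries. So the costs telescope to $O(\log n)$. What remains is to find the record of $Q$, or to learn that there is none.

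\subsection{Finding Easy Phrases}

\begin{lemma}\label{lem:easy}
In $O(\cost(Q))$ time we can test whether an entry $Q=umv$ is a stored easy phrase, and find it if so.
\end{lemma}
\begin{proof}
Let $s$ be the symbol of $Q$ with the largest identifier. An easy phrase contains a symbol created by the same splice as itself, so its youngest symbol was created by that splice too. It thus suffices to compare $Q$ with each $Q'\in E(s)$.

This is immediate for simple phrases. For blocks, we compare the lengths, the weights, the names of the prefixes of length $|u|$, and the names of the suffixes of length $|v|$. Finally, we compare $m$ with the symbols of $Q'$ starting at position $|u|+1$. If $u=\eps$, these are stored at the root. Otherwise we use Lemma~\ref{lem:access}. For $Q'=Q$ this takes $O(\cost(Q))$ time, so we reject $Q'$ once that bound is exceeded.
\end{proof}

\subsection{Finding Hard Phrases}\label{sec:hard}

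The \emph{slots} of a block are its positions, and the slots of a simple phrase are its runs. A phrase has at most $K$ slots, each holding one symbol. Every slot of a hard phrase $Q$ has $O(1)$ \emph{keys}, each of which determines $Q$. If $Q$ is simple, the only key is its run-length encoding. If $Q$ is a block, the keys are the triples $(\name(u),m,\name(v))$ for all factorizations $Q=umv$ in which $m$ covers the slot and $|m|\le c$.

We file the keys of a slot under the symbol it holds. A symbol may collect many keys, so we grade them by a measure of popularity, maintained with \emph{tokens}. A token is launched at some symbol and travels down to level $0$. Every phrase, easy or hard, forwards the tokens that visit it to its slots in cyclic order. Let $\tau(s)$ be the number of tokens that have visited $s$, and let
\[p(s)=\lfloor\log_B(\tau(s)+1)\rfloor .\]
If a slot of $Q$ holds $s$ and has received $t$ tokens, then $\tau(s)\ge t\ge\lfloor\tau(Q)/K\rfloor$. As $K\le B$, this gives
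\begin{equation}\label{eq:tokens}
t+1\ge B^{p(Q)-1}\qquad\text{and}\qquad p(s)\ge p(Q)-1 .
\end{equation}
A symbol $s$ has a doubly linked list of dictionaries $\Delta_{p(s)}(s),\dots,\Delta_0(s)$. If a slot of a hard phrase holds $s$ and has received $t$ tokens, its keys are in $\Delta_j(s)$ exactly when $B^j\le t+1$. In particular, $\Delta_0(s)$ contains all keys filed under $s$.

The \emph{debt} of $s$ is the number of slots of hard phrases that hold $s$ and were created after the last launch at $s$. At the end of each splice that creates a hard phrase, we launch one token at a symbol with the largest debt. We keep the symbols in a sorted list of groups of equal debt, so increments and resets take constant time. There are $O(n)$ launches in total, so $p(s)=O(\log n)$.

\begin{lemma}\label{lem:sizes}
An operation on $\Delta_j(s)$ takes $O(1+p(s)-j)$ time. Maintaining the dictionaries takes $O(\log n)$ time per splice.
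\end{lemma}
\begin{proof}
For $j\geq1$, at most $\tau(s)/(B^j-1)$ slots contribute to $\Delta_j(s)$. By Corollary~\ref{cor:hard}, the debts grow by $O(K)=O(\log n)$ between launches. By Lemma~\ref{lem:game}, each debt is always $O(\log^2n)=O(B^2)$. Hence $O(B^2(\tau(s)+1))$ slots contribute to $\Delta_0(s)$. In both cases $|\Delta_j(s)|=O(B^{p(s)-j+3})$, and Lemma~\ref{lem:dict} gives the first claim.

New hard phrases cause $O(K)$ insertions, which take $O(\log n)$ time. The path of the token is traversed in $O(\log n)$ time by Lemma~\ref{lem:access}. When the token moves from $Q$ to $s$, we may have to open an empty dictionary for $s$. If $t+1$ becomes $B^j$, we may also have to insert $O(1)$ keys into $\Delta_j(s)$. Then $j\ge p(Q)-1$ by~\eqref{eq:tokens}, so the move costs $O(2+p(s)-p(Q))$, with $p$ evaluated after the token has passed. These terms telescope to $O(\log n)$.
\end{proof}

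\begin{lemma}\label{lem:hard}
Testing all entries of a splice for being stored hard phrases, and finding those that are, takes $O(\log n)$ time in total.
\end{lemma}
\begin{proof}
The entries of $M_1$ are looked up directly in a dictionary $\Delta_0$. For a higher entry $Q=umv$, choose $s$ in $m$ with the smallest $p(s)$. We look for the key of this factorization in $\Delta_j(s)$ for $p(s)-j=0,1,2,4,8,\dots$, ending with $j=0$, and stop at the first success. The costs grow geometrically.

If $Q$ is stored and hard, then by~\eqref{eq:tokens} the key is present for all $j\le\max(0,p(Q)-1)$. If $Q$ is stored and easy, Lemma~\ref{lem:easy} has already found it and we skip the search. If $Q$ is not stored, it will be created with $p(Q)=0$. In every case the time is $O(2+p(s)-p(Q))$.

Let $F$ be $p$ minus the level. No token moves until the splice ends, so $F$ is fixed, and by~\eqref{eq:tokens} it satisfies the hypothesis of Corollary~\ref{cor:pot} with $R=O(\log n)$. The time for $Q$ is $O(1+F(s)-F(Q))$, and the corollary bounds the sum by $O(\log n)$.
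\end{proof}

\subsection{Conclusions}

\begin{theorem}\label{thm:equality}
The operations $\makeop$, $\concop$, and $\splitop$ can be performed deterministically in $O(\log n)$ worst-case time, with equal strings receiving equal handles.
\end{theorem}
\begin{proof}
We assemble each entry and look it up using Lemmas~\ref{lem:easy} and~\ref{lem:hard}. If it is absent, we create its record. By Corollary~\ref{cor:hard} and Lemmas~\ref{lem:names} and~\ref{lem:sizes}, all creations take $O(\log n)$ time together. No symbol is stored twice, so equal strings have the same root, and we keep the handle there.
\end{proof}

\section{Order Maintenance}\label{sec:order}

A \emph{best match} of $w$ in a set $S$ is a member of $S$ sharing the longest prefix with $w$. To place a new string in the trie of Lemma~\ref{lem:trie}, we need its best match in $\coll$. The search of~\cite{GKKLS} may fail in a large dictionary on every level, and the costs of such failures do not telescope. We use two indexes instead. The first handles small sets. The second handles any set but has slow insertions, so we apply it to a sparse sample of $\coll$.

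\subsection{Routes}

A \emph{route} is a sequence $(g,u_k,\dots,u_i)$, where $g$ is a symbol of level $k$ and each $u_j$ is a non-empty string of level-$j$ symbols. (From here on, $u_j$ does not refer to a splice.) The route $(g)$ is \emph{trivial}, and a route with $i=0$ is \emph{complete}. Each $u_j$ is represented by its name.

A string $z\in\coll$ \emph{follows} $(g)$ if $z_k$ begins with $g$ and $|z_k|>1$; we then put $z\at{g}=z_{k+1}[1]$. It follows $\sigma u$ if it follows $\sigma$ and $u$ is a proper prefix of the phrase $z\at\sigma$; then $z\at{\sigma u}$ is the symbol after this prefix. A route followed by $z$ describes a downward path in its parse tree. Let $\prec$ order level $0$ by identifiers and each higher level lexicographically.

\begin{lemma}\label{lem:trace}
For distinct $w,z\in\coll$, the routes $\sigma$ followed by both with $w\at\sigma\ne z\at\sigma$ are exactly the prefixes of one complete route, their \emph{trace}. It leads to the first mismatch of $w_0$ and $z_0$. The trace and $\lcpop(w,z)$ can be computed in $O(\log n)$ time. Two stored symbols of one level can be compared under $\prec$ in the same time.
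\end{lemma}
\begin{proof}
Let $k$ be the highest level on which $w_k$ and $z_k$ begin with the same symbol $g$. It does not involve $\$$, as otherwise it would be a common root. For $i\le k+1$, neither of $w_i,z_i$ is a prefix of the other, because only their last symbols involve $\$$.

For $i\le k$, consider the two phrases at the first mismatch on level $i+1$. They start at the same position of level $i$, and $w_i$ and $z_i$ agree up to and including that position. No phrase is a proper prefix of another. So their longest common prefix $u_i$ is non-empty and proper, and the first mismatch on level $i$ comes right after it. This defines the trace. Conversely, if $w\at\sigma\ne z\at\sigma$, the same holds for all prefixes of $\sigma$, and this forces $g$ and each $u_i$.

We find $g$ by listing the first symbols of all levels. We find $u_i$ by arithmetic for simple phrases, and for blocks by Lemma~\ref{lem:access}, with equality of names as the test. The widths give the position of the mismatch. The same descent compares two symbols.
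\end{proof}

Fix a set $S\subseteq\coll$, and let $D(\sigma)=\{z\at\sigma: z\in S\text{ follows }\sigma\}$.

\begin{lemma}\label{lem:search}
Let $S\neq\emptyset$ and $w\in\coll\setminus S$. The routes $\sigma$ followed by $w$ with $D(\sigma)\ne\emptyset$ and $w\at\sigma\notin D(\sigma)$ are exactly the prefixes of one complete route, the \emph{search route} of $w$. Every $z\in S$ following it is a best match.
\end{lemma}
\begin{proof}
Call these routes open. A route $(g)$ is open exactly when $g$ is the highest first symbol that $w$ shares with a member of $S$. A route $\sigma u$ is open exactly when $\sigma$ is open and $u$ is the longest prefix that $w\at\sigma$ shares with a member of $D(\sigma)$. This prefix is non-empty and proper by Lemma~\ref{lem:trace}. This proves the first claim.

If $z\in S$ follows the search route, that route is its trace with $w$. The trace of any other member either starts on a lower level or first deviates by having a shorter $u_j$. In both cases it leads to a leaf further to the left.
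\end{proof}

A route is \emph{stored} if $|D(\sigma)|\ge2$, or if it is trivial and $D(\sigma)\neq\emptyset$. Prefixes of stored routes are stored. The \emph{index} of $S$ has a node for each stored route $\sigma$. It keeps $D(\sigma)$ and, for each $e\in D(\sigma)$, a \emph{witness} $z\in S$ with $z\at\sigma=e$. Dictionaries give access to the trivial routes, to the elements of $D(\sigma)$, and to the children $\sigma u$ by $\name(u)$.

Our searches always return a string $z\in S$ that follows the search route, and we call such a string an \emph{answer}. Given an answer, we insert $w$ as follows. We compute the search route as the trace of $w$ and $z$, and create its missing prefixes $\sigma$ with $D(\sigma)=\{z\at\sigma\}$. We then add $w\at\sigma$ to $D(\sigma)$ for all its prefixes and for all trivial routes followed by $w$. By Lemma~\ref{lem:search}, nothing else changes in the index. This takes $O(\log n)$ time plus $O(\log n)$ dictionary operations. If $S=\emptyset$, only the trivial routes are added.

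\begin{lemma}[slow step]\label{lem:slow}
Suppose we are given a stored prefix $\sigma$ of the search route, and $w\at\sigma$. With $O(K)$ time and $O(K)$ dictionary operations, we can either find an answer or move to the next prefix of the search route, which is then stored.
\end{lemma}
\begin{proof}
If $\sigma$ is complete, any of its witnesses is an answer. Otherwise let $\sigma u$ be the next prefix. We find the longest proper prefix $u'$ of $w\at\sigma$ such that $\sigma u'$ is stored. This takes at most $K$ lookups for a block, and one predecessor query for a simple phrase. If $u'$ exists and $w\at{\sigma u'}\notin D(\sigma u')$, then $u=u'$ by Lemma~\ref{lem:search}, and we move there.

Otherwise we return the witness $z$ of $w\at{\sigma u'}$, or any witness $z$ at $\sigma$ if $u'$ does not exist. In the latter case put $u'=\eps$. The longest common prefix $u''$ of $z\at\sigma$ and $w\at\sigma$ satisfies $|u'|<|u''|\le|u|$. If it were shorter than $u$, then $|D(\sigma u'')|\geq2$, contrary to the choice of $u'$. So $z$ follows $\sigma u$. This route is not stored, so $D(\sigma u)$ has one element, and $z$ follows the rest of the search route as well.
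\end{proof}

\subsection{Small Sets}

\begin{lemma}\label{lem:small}
If $|S|=\log^{O(1)}n$, then finding a best match and inserting a string take $O(\log n)$ time.
\end{lemma}
\begin{proof}
All dictionaries of the index have size $B^{O(1)}$, so they work in constant time. Each node counts the insertions whose search route passed through it, and points to a \emph{heavy} child with the largest count. Every child has a positive count, and a child that is not heavy has at most half the count of its parent.

We find the trivial prefix of the search route by trying all levels. At a node $\sigma$ with heavy child $\sigma u$, we compare names to check whether $u$ is a proper prefix of $w\at\sigma$. If so, we read $w\at{\sigma u}$ and check that it is not in $D(\sigma u)$. By Lemma~\ref{lem:search}, both checks succeed exactly when $\sigma u$ is the next prefix, and then we move there. These moves take $O(\log n)$ time in total, by Lemma~\ref{lem:access}.

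In every other case we have spent $O(K)$ time, and we make a slow step. It ends the search or moves to a child that is not heavy. There are thus $O(1+\log|S|)$ slow steps, which take $O((\log\log n)^2)$ time together.
\end{proof}

\subsection{Large Sets}

\begin{lemma}\label{lem:large}
For arbitrary $S$, a best match can be found in $O(\log n)$ time, with insertions taking $O(\log^4n)$ time.
\end{lemma}
\begin{proof}
Call a phrase \emph{listed} if it belongs to $D(\sigma)$ for a stored $\sigma$. Call a symbol \emph{sorted} if it occurs in a listed phrase. We flag the sorted symbols, and keep those of each level in a balanced search tree and in an order-maintenance list, ordered by $\prec$. For a stored non-trivial $\sigma$, the symbols of $D(\sigma)$ are sorted, and we keep them in a search tree of their own. The search routes of all insertions are kept in the structure of Lemma~\ref{lem:seq}. Their non-trivial prefixes are exactly the stored non-trivial routes.

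We next define \emph{familiar} proper prefixes. A prefix of a simple phrase, or a prefix of length at most $2c$, is familiar if all its symbols are sorted. A longer prefix $u$ of a block is familiar if some listed phrase begins with it. We record this by setting bit $|u|$ of a mask at the block in $\name(u)$. Familiarity is tested in constant time and is closed under taking prefixes. Proper prefixes of listed phrases are familiar, and familiar prefixes consist of sorted symbols.

An insertion lists $O(\log n)$ phrases, so it sorts $O(K\log n)$ symbols. Each of them needs $O(\log n)$ comparisons, which take $O(\log n)$ time apiece by Lemma~\ref{lem:trace}. This dominates the insertion time.

To search for $w$, we find the trivial prefix $(g)$ of its search route by binary search over the levels, using $O(\log\log n)$ lookups. From there we build a \emph{guessed route}, which makes no use of the nodes of the index. As long as the current symbol of $w$ is a phrase with a non-empty familiar proper prefix, we append the longest such prefix. This takes $O(\log n)$ time by Lemma~\ref{lem:access}. Lemma~\ref{lem:seq} then gives the longest stored prefix $\sigma$ of the guessed route.

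We claim that $\sigma$ is a prefix of the search route. Suppose that the two routes share a stored incomplete prefix $\sigma'$, and that the search route continues with $u$. Then $u$ is a prefix of a listed phrase, so the guess continues with some $u^*$ at least as long. If $\sigma'u^*$ is stored, then $u^*$ is a prefix of a member of $D(\sigma')$, and so $u^*=u$. The claim follows by induction.

We make one slow step at $\sigma$, in $O(\log n)$ time. If it gives no answer, it moves to a stored route $\sigma u$. By the choice of $\sigma$, the guess at $\sigma$ was strictly longer than $u$. Therefore $e=w\at{\sigma u}$ is sorted, and we find its neighbors in $D(\sigma u)$ with $O(\log n)$ constant-time comparisons.

The symbols from which the rest of the search route can be followed form an interval of $\prec$. This holds by induction on the level, because the phrases that begin with a fixed prefix followed by a symbol from an interval again form an interval. Our interval contains $e$ and some member of $D(\sigma u)$, so it contains one of the two neighbors. The witness of that neighbor is an answer, and we identify it by computing the traces of both witnesses with $w$.
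\end{proof}

\subsection{Buckets}

We keep the strings $z\$$, for $z\in\coll$, in the trie of Lemma~\ref{lem:trie}, with $\$$ smaller than all letters. Each node stores its string depth and one leaf below it. This answers $\compop$ and $\lcpop$ in constant time. We also keep $\coll$ in a balanced search tree with subtree sizes.

Given $z\in\coll$ and a length $L$, we can find the place of $z[..L]$ in the trie in $O(\log n)$ time. Two binary searches give the first and the last string sharing $L$ letters with $z$. Their lowest common ancestor is the highest node at or below that place.

Some strings are \emph{samples}, and they have a search tree of their own. Cutting the sorted order before each sample divides $\coll$ into \emph{buckets}.

\begin{lemma}\label{lem:buckets}
With $O(\log n)$ time per string added to $\coll$, we can maintain an index of Lemma~\ref{lem:large} on the samples and, for each bucket, at most two indexes of Lemma~\ref{lem:small} that together contain all its strings.
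\end{lemma}
\begin{proof}
A bucket has its \emph{own} index, which receives every string added to the bucket. It is \emph{ready} once a cursor has swept it and inserted all its strings into this index. Initially there is one ready bucket, containing $\eps$. Only ready buckets are split. Both halves inherit the index of their parent, which is never modified again, and start with empty own indexes. Each addition to a bucket advances its cursor by five strings, inserting those still missing. So a bucket born with $s$ strings is ready after at most $\lceil s/4\rceil$ additions. Its \emph{counter} is the number of additions after it became ready.

We keep two copies of the sample index, each with its own flags and masks, and searches use the active copy. A background process gets $\Theta(\log n)$ time after each addition and works in rounds. A round picks a bucket with the largest counter, and ends at once if that counter is zero. Otherwise it resets the counter, freezes it, and chooses the current median $z$ of the bucket. It then inserts $z$ into the idle copy. Next, in one uninterrupted step, it swaps the copies, makes $z$ a sample, and splits the bucket before $z$. Finally, it inserts $z$ into the other copy. The pauses are harmless, since the contents and names of stored symbols never change.

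A round spans at most $a=O(\log^4n)$ additions. By Lemma~\ref{lem:game}, all counters are at most some $X=O(\log^5n)$, and we take $X\ge a$. A bucket born with $s$ strings has at most $s+\lceil s/4\rceil+X$ strings until it is picked, and gains at most $a$ more before it is split. Its halves are thus born with at most $5s/8+3X$ strings. By induction, every bucket is born with at most $8X$ strings. All bucket indexes therefore have size $O(X)$, and Lemma~\ref{lem:small} applies.
\end{proof}

\subsection{Conclusions}

\begin{theorem}\label{thm:main}
There is a deterministic data structure that maintains a persistent collection of strings over an ordered alphabet, with $\makeop$ (of one letter), $\concop$, and $\splitop$ in $O(\log n)$ worst-case time, and $\compop$ and $\lcpop$ in $O(1)$ worst-case time. Here $n$ is the total length of the strings, which is assumed to fit in a machine word. After $t$ updates, the structure occupies $O(t\log n)$ words.
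\end{theorem}
\begin{proof}
We perform an update by Theorem~\ref{thm:equality}, which also tells us whether a resulting string $w$ is new. If it is, we find its best match in the rest of the collection. When there are no samples yet, we search the only bucket.

Otherwise we find a best match $z$ among the samples and compute $L=\lcpop(w,z)$ by Lemma~\ref{lem:trace}. We locate $z[..L]$ in the trie and look for a continuation with the next letter of $w\$$. If there is none, $z$ is a best match overall. If there is one, the strings below it include all best matches. They are consecutive and none of them is a sample, so they lie in one bucket. We find this bucket from any leaf below the continuation, and search its indexes.

Given a best match, Lemma~\ref{lem:trace} yields the branching depth and the two mismatching letters. This lets us insert $w\$$ into the trie. We then insert $w$ into the search tree and into its bucket, using constant-time comparisons and Lemma~\ref{lem:buckets}. Each step takes $O(\log n)$ time. Every component uses space at most proportional to the time spent on it, which gives the space bound.
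\end{proof}

\section{Adding Long Explicit Strings}\label{sec:long}

Let $T=(\log\log n)^2/\log\log\log n$. An exponential search tree with $d$ keys of $O(\log n)$ bits takes linear space and supports the operations of Lemma~\ref{lem:dict} in $O(\min\{T,\ \log\log d+\log_Bd\})$ time~\cite{AT}.

\begin{theorem}\label{thm:long}
If the letters are integers of $O(\log n)$ bits, the structure of Theorem~\ref{thm:main} can also add an explicitly given string $w$ in $O(\log n+|w|T)$ worst-case time.
\end{theorem}
\begin{proof}
We change the dictionary of letters, the dictionaries $\Delta_0(s)$, and the dictionaries of trie edges from Lemma~\ref{lem:names}. Their keys can be encoded in $O(\log n)$ bits. Each of them keeps its first $B^{\lceil\log\log B\rceil}$ keys as in Lemma~\ref{lem:dict}, and the others in an exponential search tree. The first part costs $O(1+\min\{\log\log B,\log_Bn\})=O(\log\log n)$ time per operation. The second part is used only when the total number $d$ of keys satisfies $\log\log d=O(\log_Bd)$. So an operation takes $O(\min\{T,1+\log_Bd\})$ time, and the earlier analysis remains valid.

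We compute $w_0,w_1,\dots$ explicitly; their total length is $O(|w|)$. Each phrase $Q$ is compared directly with the list $E(s)$ of its youngest symbol. It is also looked up in the trie of hard blocks or, if it is simple, in $\Delta_0(s)$. A missing phrase is created as a hard phrase. Building its tree, preparing its names, and filing its keys take $O(K|Q|)$ time and $O(|Q|)$ dictionary operations.

We launch a token whenever at least $\log n$ slots have been created since the last launch, and once at the end if any slot was created. The debts still grow by $O(\log n)$ between launches, which is all that the size bound in Lemma~\ref{lem:sizes} needs. The tokens take $O(|w|+\log n)$ time. Finally, we insert $w$ into the trie as in Theorem~\ref{thm:main}.
\end{proof}

\end{document}
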